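\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\IP}{(\mathbf{I}-\mathbf{P})}
\newcommand{\pl}{\parallel}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[From the Boltzmann equation to discontinuous Euler flows]{From the Boltzmann equation with Diffuse Boundary to Discontinuous Euler flows: Curved Vortex Sheets and Contact Surfaces}
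\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain discontinuous three-dimensional solutions of the compressible and of the incompressible Euler equations as limits of well-prepared solutions of the hard sphere Boltzmann equation in a channel with diffuse boundary. The limiting flows are analytic along a family of material surfaces and merely bounded across them. They may contain curved moving vortex sheets and temperature jumps, and they need not match the velocity or the temperature of the walls. In the compressible case the amplitude is small but independent of the Knudsen number. In the incompressible case the data have any size, and the limit holds for a short time at all Reynolds numbers $\mathrm{Re}\gtrsim\log(1/\mathrm{Ma})$. For flows of bounded variation the rate in the Reynolds number is optimal. The proof inverts the linearized problem on a triangle in the complex time plane and produces an approximate solution with exponentially small error.
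\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question of kinetic theory is which motions of an ideal fluid can be recovered from a rarefied gas. The gas is described by a density $F(t,x,v)\ge0$. Let the Strouhal and Mach numbers equal $\e\in(0,1]$, and let the Knudsen number be $\e\kappa$, so that $1/\kappa$ is the Reynolds number. The Boltzmann equation then reads
\begin{equation}\label{B}
\e\p_tF+v\cdot\nabla_xF=\frac1{\e\kappa}Q(F,F),\qquad x=(x_\pl,x_3)\in\Omega:=\T^2\times I,\quad I:=(-1,1).
\end{equation}
Here $\T=\R/2\pi\Z$, and $Q=Q_+-Q_-$ is the symmetric bilinear hard sphere operator determined by
\[
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\mathfrak u|\,\{F(v')F(v_*')-F(v)F(v_*)\}\dd\mathfrak u\dd v_*,
\]
with $v'=v-((v-v_*)\cdot\mathfrak u)\mathfrak u$ and $v_*'=v+v_*-v'$. Put $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and let $n$ be the outward normal. On the walls we impose the \textit{diffuse boundary condition}
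\begin{equation}\label{BC}
F(t,x,v)=\sqrt{2\pi}\,\mu(v)\int_{n\cdot v_*>0}F(t,x,v_*)(n\cdot v_*)\dd v_*\qquad\text{for }x\in\p\Omega,\ n\cdot v<0 .
\end{equation}

We let $\kappa\to0$. If $\e=1$, the formal limit is the Maxwellian whose density, velocity and temperature solve the compressible Euler equations
\begin{equation}\label{CE}
\begin{gathered}
\p_t\rho+\nabla\cdot(\rho u)=0,\qquad \p_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla(\rho\Theta)=0,\\
\p_t\big(\rho(|u|^2+3\Theta)\big)+\nabla\cdot\big(\rho u(|u|^2+5\Theta)\big)=0 .
\end{gathered}
\end{equation}
If also $\e\to0$, one expects the incompressible Euler equations with heat convection
\begin{equation}\label{IE}
\p_tu+u\cdot\nabla u+\nabla\Pi=0,\qquad\nabla\cdot u=0,\qquad\p_t\theta+u\cdot\nabla\theta=0 .
\end{equation}
In both cases the only boundary condition is $u\cdot n=0$. An ideal fluid can slip, either along a wall or along an interior vortex sheet. A gas replaces the slip by a shear layer of thickness $\sqrt\kappa$, in which disturbances may grow like $e^{ct/\sqrt\kappa}$. This instability is the main obstacle to the limit.

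For smooth flows without boundary, the two limits go back to Nishida \cite{Ni78}, Caflisch \cite{Caf} and De Masi--Esposito--Lebowitz \cite{DEL}, and to Saint-Raymond \cite{SR} for renormalized solutions. Specular or nearly specular walls create no shear layer at leading order; they are treated in \cite{BGP,GHW,JLT}. For the diffuse wall of a half space, Jang and Kim \cite{JK} derived the incompressible Euler equations for analytic data. Cao, Jang and Kim \cite{CJK}, whose paper is our starting point, added heat convection for a temperature that matches the wall. Both works take $\e$ exponentially small, namely $\e=e^{-\mathfrak C(T+1)/\kappa}$ in \cite{CJK}. Power laws were reached by Kim and Nguyen \cite{KN} ($\e=\kappa^N$, $N\gg1$) and by Jiang, Wang, Wu and Zhang \cite{JWWZ} ($\e=\kappa$), in both cases for a limit that is a shear flow. The corresponding Navier--Stokes results for analytic data are in \cite{SC,WWZ}.

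Much less is known for discontinuous flows. Shocks, contact discontinuities and Riemann solutions have been derived from the Boltzmann equation under planar symmetry \cite{Yu,HWY,HWWY,CKK}. The limit toward vortex sheets is named as an open problem in \cite{KL}. In the whole plane, and for vorticity of one sign, Bae and Kim \cite{BK} proved convergence of a subsequence to some Delort solution of the incompressible equations. Within the Euler equations, analytic vortex sheets exist \cite{SSBF} and are limits of thin layers \cite{BP,CLS,EFM2,EFM3}. We know of no derivation from the Boltzmann equation of a curved vortex sheet or contact surface of \eqref{CE}, or of a three-dimensional vortex sheet of \eqref{IE}, even without walls.

The purpose of this paper is to treat slip at the walls and slip in the interior together, uniformly in the Mach number. We consider flows that are analytic along a family of material surfaces $x_3=y+\xi(t,x_\pl,y)$, and only bounded and measurable in the label $y$. We call them \textit{laminated} (Definition \ref{def:lam}).

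Throughout we use the notation
\begin{equation}\label{scales}
h:=\sqrt\kappa,\qquad \ell:=\e\kappa,\qquad \n:=\frac1{h(h+\e)}\ge\frac1{2h}.
\end{equation}
Note that $\e\ell=(\e h)^2$. For $F=\mu+\e\sqrt\mu f$, equation \eqref{B} becomes
\begin{equation}\label{Bf}
\mathcal B(f):=\p_tf+\frac1\e v\cdot\nabla_xf+\frac1{(\e h)^2}\big(Lf-\e\Gamma(f,f)\big)=0,
\end{equation}
where $Lf=-2\mu^{-1/2}Q(\mu,\sqrt\mu f)$ and $\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$. We write \eqref{BC} as $f=P_\gamma f$ for $n\cdot v<0$. The null space of $L$ is spanned by
\[
\psi_0=\sqrt\mu,\qquad\psi_i=v_i\sqrt\mu\ \ (i=1,2,3),\qquad\psi_4=\tfrac12(|v|^2-5)\sqrt\mu .
\]
Let $\PP$ be the orthogonal projection onto it, and let $\langle f,g\rangle=\int fg\dd v$. With $\w=e^{|v|^2/8}$ and the collision frequency $\nu\sim1+|v|$, set
\[
|f|_\w=\sup_v\w|f|,\qquad|f|_{\w/\nu}=\sup_v\w|f|/\nu,\qquad|f|_\nu=\|\sqrt\nu f\|_{L^2_v}.
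\]

We use the following standard facts \cite{Caf,Guo02,Guo10}. One has $\PP\Gamma=0$ and
\begin{equation}\label{facts}
\langle Lf,\bar f\rangle\gtrsim|\IP f|_\nu^2,\qquad|\Gamma_\pm(f,g)|_{\w/\nu}\lesssim|f|_\w|g|_\w,\qquad|\langle\Gamma(f,g),\tilde f\rangle|\lesssim|f|_\nu|g|_\nu|\tilde f|_\nu .
\end{equation}
Next, $L=\nu-K$ with $K=K_+-K_-$ and $K_+f=2\Gamma_+(\sqrt\mu,f)$. The kernels of $\w K_\pm\w^{-1}$ are bounded by $C|v-v_*|^{-1}e^{-c|v-v_*|^2}$, and their integrals in $v_*$ are bounded by $C/(1+|v|)$. Hence for each $\iota>0$ there is $R$ such that
\begin{equation}\label{Kc}
|Kf|_\w\le\iota|f|_\w+R\int_{|v|\le R}|f|\dd v .
\end{equation}
Finally, for $i\in\D:=\{1,2,4\}$ we have $\PP(v_3\psi_i)=0$, and $\chi_i:=L^{-1}(v_3\psi_i)$ satisfies $\PP\chi_i=0$ and $|\chi_i|_\w<\infty$. By parity,
\begin{equation}\label{eta}
\langle v_3\chi_i,\psi_j\rangle=\eta_i\delta_{ij}\quad(0\le j\le4),\qquad\eta_1=\eta_2>0,\quad\eta_4>0 .
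\end{equation}

Here is a short form of our result. The full statement is Theorem \ref{main} in Section \ref{sec:main}.

\begin{theorem}[Informal statement]\label{informal}
\begin{enumerate}
\item Every laminated solution of \eqref{CE} of small amplitude is, on a fixed time interval, the strong limit as $\kappa\to0$ of nonnegative solutions of \eqref{B}, \eqref{BC} with $\e=1$.
\item Let $(u_{in},\theta_{in})$ be analytic in $x_\pl$ and bounded in $x_3$, with $u_{in}$ divergence-free and tangent to the walls. Let $\mathfrak C>0$. On a fixed time interval, \eqref{IE} has a laminated solution with these data. It is the strong limit of the fluctuations of nonnegative solutions of \eqref{B}, \eqref{BC} as $\e,\kappa\to0$ with $\e\ge e^{-\mathfrak C/\kappa}$.
\end{enumerate}
For flows of bounded variation across the surfaces, the $L^1$ errors are $O(\sqrt\kappa)$ and $O(\sqrt\kappa+\e)$ respectively.
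\end{theorem}

Part (2) covers every power law $\kappa=\e^q$ with $q>0$, every faster decay of $\kappa$, and relations $\e=e^{-C/\kappa}$ as in \cite{CJK}. The result has the following limits. The time is short and the walls are flat. Reynolds numbers $o(\log(1/\e))$ are not treated. The kinetic initial data are well prepared: they are produced by the proof, and only exponentially small perturbations of them are allowed.

We now describe the strategy. Since disturbances may grow like $e^{ct/h}$, we look for an approximate solution with error $e^{-c\n}$. Section \ref{sec:B} shows that this suffices. The remainder is controlled by the $L^2$--$L^\infty$ method of \cite{Guo10,GJJ,EGKM}, with no derivatives. We also show that the negative part of such an approximate solution becomes exponentially small by itself, which yields nonnegative data.

Section \ref{sec:F} constructs the approximate solution. It solves no Prandtl equation and uses three devices. First, we take the label $y$ as the normal coordinate. This removes the normal transport of $u$ and $\theta$, so that they need no regularity in $y$ beyond what viscosity provides. Such semi-Lagrangian coordinates are classical \cite{Zak}, and analytic foliations are the basis of \cite{BP,EFM2,EFM3}.

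Second, the nonlinear terms lose one derivative in $t$ and $x_\pl$, and we must recover it. An initial value problem is ill suited to this, because sound waves emitted from the layers destroy analyticity in time. We use instead a right inverse of the linearization on functions holomorphic in a triangle of the complex $t$-plane. Such functions are superpositions of $e^{\lambda t+ik\cdot x_\pl}$ with $\lambda$ on three rays, as in the transform method for convex polygons \cite{Fok}. We let the rays issue from $\max(1,|k|)/2$. They then pass between the spectrum of the heat equation and that of sound, and the resolvent gains a full derivative on them, uniformly in $\e$ and $\kappa$. The Knudsen layers are handled by a steady problem with a small penalization, a device familiar from half-space problems \cite{UYY}.

Third, the remaining kinetic terms lose derivatives but carry small factors. We iterate about $c\n$ times and shrink the domain slightly at each step, as in Neishtadt's averaging method \cite{Nei}.

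Implicit constants never depend on $\e$, $\kappa$, the amplitude $\delta$, or the parameters $\zeta,\sigma,\omega,\mathsf M$ introduced below. They may depend on the radius of analyticity $r$. Suprema are essential suprema.

\section{Boltzmann estimate}\label{sec:B}

\subsection{Expansion in material coordinates}

Let $x_3=y+\xi(t,x_\pl,y)$ with $\xi=0$ at $y=\pm1$. Put
\[
J=1+\p_y\xi,\qquad a=\e\p_t\xi+v_\pl\cdot\nabla_\pl\xi .
\]
Since $\p_ya=\e\p_tJ+v_\pl\cdot\nabla_\pl J$, the operator $J(\p_t+\e^{-1}v\cdot\nabla_x)$ becomes
\begin{equation}\label{T}
\begin{split}
\mathcal Tf&=J\p_tf+\e^{-1}Jv_\pl\cdot\nabla_\pl f+\e^{-1}(v_3-a)\p_yf\\
&=\p_t(Jf)+\e^{-1}v_\pl\cdot\nabla_\pl(Jf)+\e^{-1}\p_y\big((v_3-a)f\big).
\end{split}
\end{equation}
Our unknown is $W=(\xi,u_\pl,\theta,p,g)$, where only $g$ depends on $v$. We \textit{define}
\begin{equation}\label{u3}
u_3:=\p_t\xi+u_\pl\cdot\nabla_\pl\xi ,
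\end{equation}
and we write $(U_1,U_2,U_4)=(u_1,u_2,\theta)$. Let $M$ be the Maxwellian with pressure $1+\e p$, velocity $\e u$ and temperature $1+\e\theta$. Its density is $\rho=1+\e\tilde\rho$ with $\tilde\rho=(p-\theta)/(1+\e\theta)$. The function
\[
m(p,u,\theta):=\frac{M-\mu}{\e\sqrt\mu}=p\psi_0+u\cdot v\sqrt\mu+\theta\psi_4+O(\e|(p,u,\theta)|^2)
\]
is holomorphic near the origin for the norm $|\cdot|_\w$, uniformly in $\e$. We look for solutions
\[
F=\mu+\e\sqrt\mu\,(m+g+f_R)
\]
with a remainder $f_R$, and we impose
\begin{equation}\label{WBC}
\xi=\theta=0,\quad u_\pl=0,\quad g=P_\gamma g\ \text{ for }n\cdot v<0,\qquad\text{at }y=\pm1 .
\end{equation}
Then $M$ is a multiple of $\mu$ on the walls, so $m+g$ satisfies the diffuse boundary condition. We do not require $\PP g=0$.

For $E=(E_0,\dots,E_4)$, let $\mathcal M(E)$ be the element of $\ker L$ with $\langle\mathcal M(E),\psi_j\rangle=E_j$.

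\begin{proposition}\label{prop:exp}
The residual $\mathcal N(W):=J\mathcal B(m+g)$ equals
\begin{equation}\label{N}
\mathcal N(W)=\mathcal M(E(W))+\IP\mathcal Tm+\mathcal Tg+\frac J{(\e h)^2}\big(Lg-\e\Gamma(2m+g,g)\big),
\end{equation}
where, with $\mathsf e=\frac32p-\frac52\tilde\rho+\frac\e2\rho|u|^2$,
\begin{equation}\label{E}
\begin{split}
E_0&=\e^{-1}\big(\p_tJ+\nabla_\pl\cdot(Ju_\pl)\big)+\p_t(J\tilde\rho)+\nabla_\pl\cdot(J\tilde\rho u_\pl),\\
(E_1,E_2,E_3)&=\p_t(J\rho u)+\nabla_\pl\cdot(J\rho u_\pl\otimes u)+\e^{-1}\big(J\nabla_\pl p-\nabla_\pl\xi\,\p_yp,\ \p_yp\big),\\
E_4&=\p_t(J\mathsf e)+\nabla_\pl\cdot\big(J(\mathsf e+p)u_\pl\big)+\p_y(p\,\p_t\xi).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
The collision terms follow from $Lm=\e\Gamma(m,m)$, which is $Q(M,M)=0$. Moreover $\sqrt\mu\,\mathcal Tm=\e^{-1}\mathcal TM$. Test the second form of \eqref{T} with $1$, $v$ and $(|v|^2-5)/2$. The corresponding moments of $M$ are $\rho$, $\e\rho u$ and $-1+\e\mathsf e$. Those of $vM$ are $\e\rho u$, $\e^2\rho u\otimes u+(1+\e p)\mathrm{Id}$ and $\e^2(\mathsf e+p)u$. By \eqref{u3}, those of $(v_3-a)M$ are therefore
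\[
0,\qquad(1+\e p)(-\nabla_\pl\xi,1),\qquad\e(1+\e p)\p_t\xi .
\]
This gives \eqref{E}.
\end{proof}

No $y$-derivative of $u_\pl$ or $\theta$ occurs in \eqref{E}. This allows the next definition. For $0<r\le1$ let $D_r$ be the set of complex $(t,x_\pl)$ with $|t|<r$ and $|\operatorname{Im}x_\pl|<r$.

\begin{definition}\label{def:lam}
A \emph{laminated flow of radius $r$ and size $\delta\le\frac12$} is a quadruple $(\xi,u_\pl,\theta,\Pi)$ with the following properties. It is periodic in $x_\pl$, real for real $(t,x_\pl)$, and $\xi=0$ at $y=\pm1$. The map $(\xi,\p_y\xi,u_\pl,\theta,\Pi,\p_y\Pi):D_r\to L^\infty(I)$ is holomorphic and bounded by $\delta$. Finally, one of the following holds.
\begin{enumerate}
\item[(C)] $E=0$ in \eqref{E}, with $\e=1$ and $p=\Pi$.
\item[(I)] With $D_t=\p_t+u_\pl\cdot\nabla_\pl$,
\[
\p_tJ+\nabla_\pl\cdot(Ju_\pl)=0,\qquad JD_tu+\big(J\nabla_\pl\Pi-\nabla_\pl\xi\,\p_y\Pi,\ \p_y\Pi\big)=0,\qquad D_t\theta=0 .
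\]
\end{enumerate}
The flow has \emph{bounded variation} if the above map is also bounded and holomorphic into $BV(I)$.
\end{definition}

The change of variables $y\mapsto x_3$ is bi-Lipschitz. In the variables $(t,x)$, a laminated flow is thus a bounded weak solution of \eqref{CE}, with $\Theta=1+\theta$, or of \eqref{IE}, and $u\cdot n=0$ on the walls. A jump of $u_\pl$ or $\theta$ at $y=y_0$ is a vortex sheet or a temperature jump on the surface $x_3=y_0+\xi(t,x_\pl,y_0)$. Lemma \ref{lem:exist} constructs such flows.

\subsection{$L^\infty$-estimate}

The next lemma is a weighted form of the estimate in \cite{Guo10,EGKM}. Length is measured in mean free paths.

\begin{lemma}\label{lem:inf}
There is $\gamma_0>0$ with the following property. Let $\ell\le\gamma_0$, $0\le\vartheta\le1$, and $\mathfrak e(x)=e^{-\gamma|x_3-z_0|}$ with $0\le\gamma\le\gamma_0$. Suppose $\sup|f|_\w<\infty$ and
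\[
\p_tf+v\cdot\nabla_xf+\nu f=\vartheta Kf+S\ \text{ in }(0,T)\times\R^2\times(-\ell^{-1},\ell^{-1}),\qquad f=P_\gamma f+f_{\rm b}\ \text{ for }n\cdot v<0 .
\]
Then, with an absolute constant and with balls intersected with the slab,
\[
\sup\mathfrak e|f|_\w\lesssim\sup\mathfrak e\Big\{|f(0)|_\w+|f_{\rm b}|_\w+|S|_{\w/\nu}+\|\w^{-1}f(t)\|_{L^2(B(x,1)\times\R^3)}\Big\}.
\]
For stationary solutions the term $f(0)$ can be omitted.
\end{lemma}

\begin{proof}
Call the two sides $A$ and $B$, and put $A_{\rm b}=\sup\mathfrak e|P_\gamma f|_\w$. Take $\gamma_0|v|\le\nu/2$, and let $t_{\rm b}$ be the backward exit time. Duhamel's formula gives
\begin{equation}\label{duh}
\mathfrak e\w|f|(t,x,v)\le CB+e^{-\nu t_{\rm b}/2}A_{\rm b}+\mathcal I,\qquad
\mathcal I:=\int_0^{\min(t,t_{\rm b})}e^{-\nu\tau/2}(\mathfrak e|Kf|_\w)(t-\tau,x-\tau v)\dd\tau .
\end{equation}
In the stationary case we integrate up to $t_{\rm b}$. For all $R,\iota>0$ we claim that
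\[
\int_{|v|\le R}\mathcal I\dd v\le\iota A+C_{R,\iota}B .
\]
Indeed, very small and very large $\tau$ contribute a small multiple of $A$. For the other $\tau$, use \eqref{Kc}, the change of variables $v\mapsto x-\tau v$, and the Cauchy--Schwarz inequality.

At a wall, an outgoing velocity has $\nu t_{\rm b}\ge c/\ell$, and $P_\gamma$ satisfies \eqref{Kc} with the integral taken over outgoing velocities. So \eqref{duh} and the claim give $A_{\rm b}\le\iota A+C_\iota B$ for any $\iota$, once $\ell$ is small. Inserting this in \eqref{duh} gives a bound of the same form for $\mathfrak e\int_{|v|\le R}|f|\dd v$ at every point. By \eqref{Kc} such a bound holds for $\mathfrak e|Kf|_\w$, and hence for $\mathcal I$ itself. Thus \eqref{duh} yields $A\le A/2+CB$.
\end{proof}

\subsection{$L^2$-Energy estimate for a penalized steady problem}

For a function on $I$ define
\[
f^*(y):=\sup_{y'\in I}e^{-|y-y'|/h}|f(y')| .
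\]
If the function depends on $v$, its modulus is $|\cdot|_\w$ for unknowns such as $g$, and $|\cdot|_{\w/\nu}$ for sources such as $S$ and $G$. This convention applies to all norms below.

Given $b>0$ and numbers $c_i^\pm\in\C$, $i\in\D$, consider
\begin{equation}\label{pen}
\begin{gathered}
\ell v_3\p_yg+Lg+b\PP g=S\quad\text{in }I,\\
g-\sum_{i\in\D}c_i^\pm\chi_i\ \text{ satisfies the diffuse boundary condition at }y=\pm1 .
\end{gathered}
\end{equation}
Put $\mathcal C(y)=\sum_\pm|c^\pm|e^{-|y\mp1|/h}$.

\begin{proposition}\label{prop:pen}
Let $b$ and $\e h/b$ be sufficiently small, and $h\le1$. Then \eqref{pen} has a unique solution with $\sup|g|_\w<\infty$, and
\begin{equation}\label{pen1}
|g|_\w\le C_b(S^*+\mathcal C)\quad\text{on }I.
\end{equation}
If $\PP S=0$, then with $N=b^{-1/2}S^*+\mathcal C$ and constants independent of $b$,
\begin{equation}\label{pen2}
|g|_\w\lesssim b^{-1/4}N,\qquad|\langle v_3g,\psi_i\rangle|\lesssim b^{1/4}N\quad(i\in\D).
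\end{equation}
\end{proposition}

\begin{proof}
Use the variable $z=y/\ell$. Fix $y_0=\ell z_0$, and let $\mathfrak p=e^{-c_2b|z-z_0|}$ with a small absolute constant $c_2$. We assume $\e h=\ell/h\le c_2b/2$, so that $\mathfrak p\,e^{|y-y_0|/h}\le\mathfrak p^{1/2}$.

\textbf{Step 1. Energy.} Let $\PP S=0$. At a wall, write $g=A\sqrt\mu+g'+\sum c_i\chi_i$, where $g'$ vanishes for incoming velocities. Both $g'$ and $\chi_i$ have zero mass flux. Hence
\[
\int(n\cdot v)|g|^2\dd v=\int(n\cdot v)\Big|g'+\sum c_i\chi_i\Big|^2\dd v\ge-C|c|^2 .
\]
Multiply \eqref{pen} by $\mathfrak p^2\bar g$ and integrate. Since $|v_3|\lesssim\nu$, the term containing $\mathfrak p'$ is absorbed when $c_2$ is small. The source pairs only with $\IP g$. We obtain
\begin{equation}\label{pen3}
\int\mathfrak p^2\big(|\IP g|_\nu^2+b|\PP g|_\nu^2\big)\dd z\lesssim b^{-1}S^*(y_0)^2+\mathcal C(y_0)^2\le N(y_0)^2 .
\end{equation}

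\textbf{Step 2. Moments.} On our interval, $|\phi(z_0)|^2\lesssim\|\phi\|_2\|\p_z\phi\|_2+\ell\|\phi\|_2^2$. For $i\in\D$, the flux $\langle v_3g,\psi_i\rangle$ depends only on $\IP g$, and its $z$-derivative is $-b\langle g,\psi_i\rangle$. Thus $\phi=\mathfrak p\langle v_3g,\psi_i\rangle$ has $\|\phi\|_2\lesssim N(y_0)$ and $\|\p_z\phi\|_2\lesssim b^{1/2}N(y_0)$. This proves the second bound in \eqref{pen2}.

Next let $A_j=\langle v_3g,v_3\psi_j\rangle$ for $0\le j\le4$. By \eqref{pen} and \eqref{pen3}, $\phi=\mathfrak pA_j$ has $\|\phi\|_2\lesssim b^{-1/2}N(y_0)$ and $\|\p_z\phi\|_2\lesssim N(y_0)$. So $|A_j|\lesssim b^{-1/4}N$ everywhere. The matrix $\langle v_3\psi_i,v_3\psi_j\rangle$ is positive definite, whence $|\PP g|_\nu\lesssim\sum|A_j|+|\IP g|_\nu$. Therefore
\[
\|g\|_{L^2(\{|z-z_0|\le1\}\times\R^3)}\lesssim b^{-1/4}N(y_0).
\]
Apply Lemma \ref{lem:inf} with $\gamma=\e h$ and the source $S-b\PP g$. The term $b\PP g$ is absorbed, and $N(y)\le e^{|y-y_0|/h}N(y_0)$. This gives the first bound in \eqref{pen2}.

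\textbf{Step 3. General sources and existence.} For $0\le\vartheta\le1$, the operator $(1-\vartheta)\nu+\vartheta(L+b\PP)$ is bounded below by $cb\nu$. Step 1 and Lemma \ref{lem:inf} then give \eqref{pen1} for this operator and any $S$, uniformly in $\vartheta$. For $\vartheta=0$ the problem is solved along characteristics, since crossing the slab damps by $e^{-c/\ell}$. The method of continuity finishes the proof.
\end{proof}

\subsection{Uniform controls of the Boltzmann remainder $f_R$}

In this subsection we use the Eulerian variables $(t,x)$.

\begin{theorem}\label{thm:rem}
Given $c_*>0$ and $T\in(0,1]$, there are $\delta_1,\kappa_1>0$ with the following property. Let $\delta\le\delta_1$, $\kappa\le\kappa_1$, and
\begin{equation}\label{range}
e^{-c_*/(120\kappa)}\le\e\le1 .
\end{equation}
Put $d:=e^{-c_*\n/2}$. Suppose that $f^a=m(p,u,\theta)+g$ is real, is Lipschitz on $[-T,T]\times\bar\Omega$ for almost every $v$, and satisfies the diffuse boundary condition. Suppose that $u$ and $\theta$ vanish on $\p\Omega$, and that
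\begin{equation}\label{hyp}
|(p,u,\theta)|+h|\nabla_{t,x}(p,u,\theta)|+(\e h)^{-1}|g|_\w\le\delta,\qquad|\mathcal B(f^a)|_{\w/\nu}\le(\e h)^{-1}d^2 .
\end{equation}
Then $F^a=\mu+\e\sqrt\mu f^a$ satisfies $F^a(0)\ge-\e d\sqrt\mu/\w$. Moreover, each $F_{in}\ge0$ with $|F_{in}-F^a(0)|\le2\e d\sqrt\mu/\w$ is the initial value of a solution $F=F^a+\e\sqrt\mu f_R\ge0$ of \eqref{B}, \eqref{BC} on $[0,T]$, and $|f_R|_\w\le d^{1/2}\le\ell^5$.
\end{theorem}

\begin{proof}
First we check that $d\le\ell^{10}$. If $\e\ge h$, this follows from $\ell\ge h^3$ and $\n\ge1/(2h)$. If $\e<h$, it follows from $\ell\ge\e^3$, $\n\ge1/(2\kappa)$ and \eqref{range}. In particular $|\mathcal B(f^a)|_{\w/\nu}\le d$.

\textbf{Step 1. The negative part.} Write $F^a=F^a_+-\e\sqrt\mu f_-$ with $F^a_+=\max(F^a,0)$. Since $|f^a|_\w\lesssim\delta$, the function $f_-$ is supported in $|v|\ge R_\delta$, where $R_\delta\to\infty$ as $\delta\to0$. The outgoing mass flux of $F^a$ is positive, so $f_-=0$ on the incoming boundary. The collision frequency of $F^a$ is at least $\nu/2$, and $Q_+(F^a,F^a)\ge-2Q_+(F^a_+,\e\sqrt\mu f_-)$. Therefore
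\[
(\e h)^2\big(\p_t+\e^{-1}v\cdot\nabla_x\big)f_-+\frac\nu2f_-\le\mathbf 1_{|v|\ge R_\delta}K_+f_-+2\e\Gamma_+(|f^a|,f_-)+(\e h)^2|\mathcal B(f^a)| .
\]
The right side is at most $\nu\w^{-1}\{C(R_\delta^{-1}+\delta)|f_-|_\w+d^2\}$. For small $\delta$, integration along characteristics from $t=-T$ gives
\[
\sup_x|f_-(0)|_\w\lesssim e^{-cT/(\e h)^2}+d^2 .
\]
Since $(\e h)^{-2}\ge\n/h$, we get $|f_-(0)|_\w\le d$ for small $\kappa$.

\textbf{Step 2. The $L^\infty$ bound.} As long as the fluctuation is small in $\sup|\cdot|_\w$, a nonnegative solution exists and can be continued. This is the usual iteration in which the loss term is kept on the left \cite{Guo10}. Let $A(t)=\sup_{t'\le t,\,x}|f_R|_\w$. It suffices to show that $A\le d^{1/2}$ implies $A\lesssim d^{3/4}$. The remainder solves
\[
\p_tf_R+\e^{-1}v\cdot\nabla_xf_R+(\e h)^{-2}Lf_R=\e(\e h)^{-2}\Gamma(2f^a+f_R,f_R)-\mathcal B(f^a).
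\]
Put $\phi=\sqrt{\mu/M}\,f_R$ and $B(t)=\sup_{t'\le t}\|\phi\|_{L^2_{x,v}}$. For small $\delta$ we have $(M/\mu)^{\pm1/2}\lesssim e^{|v|^2/40}$. Apply Lemma \ref{lem:inf} in the variables $t/(\e h)^2$ and $x/\ell$, with $\gamma=0$. The term with $\Gamma$ is absorbed by \eqref{facts}, and we find
\begin{equation}\label{AB}
A\lesssim d+\ell^{-3/2}B .
\end{equation}

\textbf{Step 3. The $L^2$ bound.} Let $L_M,\Gamma_M,\PP_M$ be the operators built on $M$ in place of $\mu$. By scaling, the $L^2$ bounds in \eqref{facts} hold for them uniformly. Let $\phi^\perp=(\mathbf I-\PP_M)\phi$, and let $\|\cdot\|_\nu$ be the $L^2_x$ norm of $|\cdot|_\nu$. We have
\[
\big(\p_t+\e^{-1}v\cdot\nabla_x\big)\phi+\frac{L_M\phi}{(\e h)^2}=-\frac\phi2\big(\p_t+\e^{-1}v\cdot\nabla_x\big)\log M+\frac{\e\,\Gamma_M\big(2\sqrt{\mu/M}\,g+\phi,\phi\big)}{(\e h)^2}-\sqrt{\frac\mu M}\,\mathcal B(f^a).
\]
Multiply by $\phi$ and integrate. On the walls $M$ is a multiple of $\mu$, so $\phi$ satisfies the diffuse boundary condition and the boundary term is nonnegative. Since $|g|_\w+|f_R|_\w\lesssim\e h$, the term with $\Gamma_M$ is at most $Ch^{-1}\|\phi\|_\nu\|\phi^\perp\|_\nu$. This is bounded by a small part of the dissipation $(\e h)^{-2}\|\phi^\perp\|_\nu^2$ plus $CB^2$.

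By \eqref{hyp}, $|(\p_t+\e^{-1}v\cdot\nabla_x)\log M|\lesssim\delta h^{-1}(1+|v|)^3$. Split the velocities at $|v|^2=(\e^2h)^{-1}$, which is at least $\ell^{-1/2}$. For larger $|v|$ use $|\phi|\lesssim Ae^{-|v|^2/10}$. The resulting term is bounded by
\[
C\delta h^{-1}B^2+C\delta(\e h)^{-2}\|\phi^\perp\|_\nu^2+C\ell^3A^2 .
\]
With \eqref{AB} we arrive at $\frac{d}{dt}\|\phi\|_2^2\lesssim(1+\delta/h)B^2+d^2$. Gronwall's inequality and $1/h\le2\n$ give $B\lesssim de^{C\delta\n}\le d^{9/10}$ for small $\delta$. Then \eqref{AB} gives $A\lesssim d^{3/4}$.
\end{proof}

\section{Fluid estimate}\label{sec:F}

\subsection{Function spaces and the approximate solution (Theorem \ref{thm:app})}

We first define norms in $y$. For a parameter $\omega\in(0,\infty]$ let
\[
\|f\|:=\|f\|_{L^\infty(I)}+\omega^{-1}\|f^*\|_{L^1(I)} .
\]
The corrections we construct are of order one in the layers, and the second term records that they are small in $L^1$. Clearly $\|f^*\|=\|f\|$ and $\|fg\|\le\|f\|_\infty\|g\|$. Extend $f$ to $\R/4\Z$ by even or odd reflection at $y=\pm1$. The star function of the extension is the even extension of $f^*$, and $(\mathcal K*f)^*\le|\mathcal K|*f^*$. Hence
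\begin{equation}\label{conv}
\|\mathcal K*f\|\lesssim\|\mathcal K\|_{L^1}\|f\| .
\end{equation}

To handle the term $a\p_yg$ we need analyticity in $y$ at the scale $h$. Let $\varphi(y)=\min(h,1-|y|)$. For real $|s|<1$, the map $y\mapsto y+s\varphi(y)$ is a bi-Lipschitz map of $I$ onto itself. Put $f_s(y)=f(y+s\varphi(y))$ and
\[
\|f\|_\sigma:=\sup_{s\in\C,\ |s|<\sigma\varrho}\|f_s\|,\qquad\tfrac12\le\sigma\le1 .
\]
Finiteness of this norm includes the requirement that $s\mapsto f_s$ extend holomorphically to the disc. The absolute constant $\varrho\le\frac12$ is fixed in Proposition \ref{prop:lin}. We have
\begin{equation}\label{ds}
\p_y(f_s)=(1+s\varphi')(\p_yf)_s,\qquad\p_sf_s=\varphi\,(\p_yf)_s .
\end{equation}

Next we treat $(t,x_\pl)$. Let $r_0=r/10$, and let $\Delta$ be the open equilateral triangle
\[
\Delta=\{t\in\C:\ \re(e^{2\pi ij/3}t)<r_0,\ j=0,1,2\}.
\]
For a frequency $\zeta=(\lambda,k)\in\C\times\Z^2$ put
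\[
\Lambda=1+|\lambda|+|k|,\qquad\Xi=\e\Lambda+|k|,\qquad H(\zeta)=\sup_{t\in\Delta}\big\{\re(\lambda t)+|k|(2r_0-\tfrac12\re t)\big\}.
\]
The function $H$ is subadditive, and $r_0(|\lambda|+|k|)\le H\le2r_0|\lambda|+3r_0|k|$. A \textit{representation} of a function of $(t,x_\pl)\in\sigma\Delta\times\T^2$ is a formula
\[
f=\int e^{\lambda t+ik\cdot x_\pl}\hat f\dd\mathfrak m,
\]
where $\zeta$ and the coefficient $\hat f$ are measurable functions on some measure space. Given norms $\|\cdot\|_{\zeta,\sigma}$ for the coefficients, we give $f$ the norm
\begin{equation}\label{quot}
\inf\int e^{\sigma H(\zeta)}\|\hat f\|_{\zeta,\sigma}\dd\mathfrak m,
\end{equation}
where the infimum is over all representations. We use three such spaces.

\smallskip
(a) $A^\tau_\sigma$, $\tau\ge0$, has the coefficient norm $\Lambda^\tau\|\cdot\|_\sigma$.

(b) $X_\sigma$ has coefficients $W$ that satisfy \eqref{WBC}, with the norm
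\begin{align*}
\|W\|_X={}&\Lambda^2\|\xi\|_\sigma+\Lambda\|(\p_y\xi,u_\pl,\theta,p)\|_\sigma+\e^{-1}\|(kp,\p_yp)\|_\sigma\\
&+h\Lambda^{1/2}\|\p_y(u_\pl,\theta)\|_\sigma+(\e h)^{-1}\Lambda^{1/2}\big(\|g\|_\sigma+\|\ell v_3\p_yg\|_\sigma\big).
\end{align*}
The last term is measured with $|\cdot|_{\w/\nu}$.

(c) $Y_\sigma$ has coefficients $\mathcal M(E)+G$, given as pairs $(E,G)$. We require $\langle G,\psi_j\rangle=\p_yZ_j$ with $Z_j(\pm1)=0$ for $0\le j\le4$. The norm is
\[
\|(E,G)\|_Y=\frac{\e\Lambda}\Xi\|E_0\|_\sigma+\sum_{j=1}^4\|E_j\|_\sigma+\e h\Lambda^{1/2}\|G\|_\sigma+h^{-1}\Lambda^{1/2}\|Z\|_\sigma .
\]

\smallskip
A bar, as in $\bar X_\sigma$, indicates $\omega=\infty$. Note that $\e\Lambda/\Xi\le1$. Note also that a term $E_0=\e^{-1}\nabla_\pl\cdot f$ has $Y_\sigma$-norm $\lesssim\|f\|_{A^1_\sigma}$, because $|k|\le\Xi$.

\begin{lemma}[Products, Cauchy estimates and embedding]\label{lem:sp}
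\begin{enumerate}
\item $\|fg\|_{A^\tau_\sigma}\le\|f\|_{\bar A^\tau_\sigma}\|g\|_{A^\tau_\sigma}$.
\item $\|f\|_{A^{\tau+\tau'}_{\sigma'}}\lesssim(\sigma-\sigma')^{-\tau'}\|f\|_{A^\tau_\sigma}$ for $\sigma'<\sigma$ and $0\le\tau'\le1$.
\item A periodic holomorphic map from $D_{r/2}$ to the unit ball of a Banach space has a representation, with coefficients in that space, such that $\int\Lambda^2e^{H}\|\hat f\|\dd\mathfrak m\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), multiply two representations and use that $\Lambda$ and $e^H$ are submultiplicative. Part (2) follows from $H\ge r_0(\Lambda-1)$. In (3), the coefficient of $t^je^{ik\cdot x_\pl}$ is at most $(5r_0)^{-j}e^{-5r_0|k|}$. For $j\ge1$ write
\[
t^j=\frac{j!}{2\pi i}\oint_{|\lambda|=j/(2r_0)}e^{\lambda t}\lambda^{-j-1}\dd\lambda .
\]
By Stirling's formula, this represents $t^je^{ik\cdot x_\pl}$ at the cost $C(1+j+|k|)^3(2r_0)^je^{3r_0|k|}$. The sum over $j$ and $k$ converges.
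\end{proof}

Now fix a laminated flow $(\xi_E,u_{E\pl},\theta_E,\Pi_E)$ of radius $r$ and size $\delta$, and put $p_E=\e\Pi_E$. In case (C) we take $\e=1$ and $\e_I=0$. In case (I) we take any $\e\in(0,1]$ and $\e_I=\e$. Let $V_E$ be the list of the six functions in Definition \ref{def:lam}, together with their derivatives in $(t,x_\pl)$ of order at most two. We choose
\begin{equation}\label{omega}
\omega:=h+\e_I+\sup_{D_{r/2}}\frac1{\delta h}\iint_{I\times I}e^{-|y-y'|/(4h)}|V_E(y)-V_E(y')|\dd y\dd y' .
\end{equation}
The values of $V_E$ on the closure of $D_{r/2}$ form a compact subset of $L^1(I)$. Hence $\omega\to0$ as $h+\e_I\to0$. For a flow of bounded variation, $\omega\le C(h+\e_I)$ with $C$ depending on the flow.

\begin{theorem}\label{thm:app}
There are $c_*,\delta_0,\kappa_0>0$, depending only on $r$, with the following property. If $\delta\le\delta_0$ and $\kappa\le\kappa_0$, there is $W$, real for real $(t,x_\pl)$, such that
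\begin{equation}\label{app1}
\|W\|_{\bar X_{1/2}}\lesssim\delta,\qquad\|\mathcal N(W)\|_{Y_{1/2}}\lesssim\delta e^{-c_*\n}.
\end{equation}
For real $|t|\le r_0/4$ and $x_\pl\in\T^2$ it satisfies
\begin{equation}\label{app2}
\|(\p_y\xi,p,u,\theta)-(\p_y\xi_E,p_E,u_E,\theta_E)\|_{L^1(I)}\lesssim\delta\omega .
\end{equation}
\end{theorem}

The proof compares $\mathcal N$ with the constant coefficient operator
\begin{equation}\label{Lin}
\mathcal LW:=\mathcal M(E^{\rm lin}W)+\frac1\e\sum_{i\in\D}\p_yU_i\,v_3\psi_i+\frac1\e v_3\p_yg+\frac{Lg}{(\e h)^2},
\end{equation}
where $E^{\rm lin}$ is the linear part of \eqref{E}:
\[
E^{\rm lin}W=\Big(\p_t(p-\theta)+\frac{\nabla_\pl\cdot u_\pl+\p_y\p_t\xi}\e,\ \ \p_tu_\pl+\frac{\nabla_\pl p}\e,\ \ \p_t^2\xi+\frac{\p_yp}\e,\ \ \p_t\big(\tfrac52\theta-p\big)\Big).
\]
We write $\mathcal L_\zeta$ for its action on a coefficient of frequency $\zeta$.

\subsection{Green's function and integral representation}

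Put $\lambda_k=\frac12\max(1,|k|)$ and
\[
\mathcal G:=\{(\lambda_k+\tau e^{2\pi ij/3},k):\ \tau\ge0,\ j=0,1,2,\ k\in\Z^2\}.
\]
On $\mathcal G$ we have $|\lambda|\sim\Lambda$ and $|\arg\lambda|\le2\pi/3$. The first lemma shows that only these frequencies are needed.

\begin{lemma}\label{lem:rays}
Every $S\in Y_\sigma$ has a representation with all frequencies in $\mathcal G$, for which the integral in \eqref{quot} is at most $C\|S\|_{Y_\sigma}$.
\end{lemma}

\begin{proof}
It suffices to represent one exponential with $\zeta\notin\mathcal G$. Then $z=\lambda-\lambda_k$ lies inside one of the three sectors $\Sigma$ bounded by the rays $\R_+e^{2\pi ij/3}$. There is a vertex $t_\Sigma$ of $\Delta$ with $\sup_{t\in\Delta}\re(z't)=\re(z't_\Sigma)$ for all $z'\in\bar\Sigma$. Consequently
\begin{equation}\label{Hlin}
H(\lambda_k+z',k)=2r_0|k|+\re(z't_\Sigma)+O(1)\qquad\text{for }z'\in\bar\Sigma .
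\end{equation}
Let $\tilde z$ be the mirror image of $z$ in the nearer boundary ray, and let $D=|z-\tilde z|$. Then $\tilde z\notin\bar\Sigma$, $D\lesssim\Lambda$, and $|z'-\tilde z|\ge|z'-z|\ge D/2$ on $\p\Sigma$. For $t\in\sigma\Delta$ the function $e^{z'(t-\sigma t_\Sigma)}$ is bounded on $\Sigma$. Cauchy's formula therefore gives
\[
e^{\lambda t}=\frac1{2\pi i}\int_{\p\Sigma}e^{(\lambda_k+z')t}\,e^{\sigma(z-z')t_\Sigma}\frac{(z-\tilde z)^2}{(z'-z)(z'-\tilde z)^2}\dd z' .
\]
By \eqref{Hlin}, the second exponential compensates the change of $e^{\sigma H}$. Each weight in $\|\cdot\|_Y$ grows at most by the factor $1+|z'-z|/\Lambda\lesssim|z'-z|/D$. Finally $\int_{\p\Sigma}D|z'-z|^{-2}|\mathrm dz'|\lesssim1$.
\end{proof}

Next we solve the fluid part of the linear problem. With $w=\lambda\xi$, it reads
\begin{equation}\label{fl}
\begin{split}
\lambda(p-\theta)+\e^{-1}(ik\cdot u_\pl+\p_yw)&=E_0,\\
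\lambda u_j+\e^{-1}ik_jp-\p_y(\eta_1\kappa\p_yu_j-R_j)&=E_j\qquad(j=1,2),\\
\lambda w+\e^{-1}\p_yp&=E_3,\\
\lambda(\tfrac52\theta-p)-\p_y(\eta_4\kappa\p_y\theta-R_4)&=E_4,
\end{split}
\end{equation}
with $u_\pl$, $w$ and $\theta$ vanishing at $y=\pm1$.

\begin{lemma}\label{lem:fl}
Let $\zeta\in\mathcal G$, and let $\kappa\Lambda$ and $\varrho$ be smaller than an absolute constant. Then \eqref{fl} has a unique solution. With
\[
N_{\rm f}:=\frac{\e\Lambda}\Xi\|E_0\|_\sigma+\sum_{j=1}^4\|E_j\|_\sigma+h^{-1}\Lambda^{1/2}\sum_{i\in\D}\|R_i\|_\sigma
\]
it satisfies, for $i\in\D$,
\begin{multline*}
\Lambda\|(w,u_\pl,\theta)\|_\sigma+\frac\Lambda\Xi\|\p_yw\|_\sigma+\frac{\Xi\|p\|_\sigma+\|\p_yp\|_\sigma}\e\\
+h\Lambda^{1/2}\|\p_yU_i\|_\sigma+\|\p_y(\eta_i\kappa\p_yU_i-R_i)\|_\sigma\lesssim N_{\rm f}.
\end{multline*}
\end{lemma}

\begin{proof}
In Steps 1--3 we replace $\|\cdot\|_\sigma$ by $\|\cdot\|$. Put $\mathfrak d=h\Lambda^{-1/2}$ and $\tilde\Xi=1+\Xi$. Note that $\tilde\Xi\mathfrak d\lesssim(\kappa\Lambda)^{1/2}$ is small.

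\textbf{Step 1. The heat equations.} Let $\beta_1=\eta_1$ and $\beta_4=\frac25\eta_4$. Let $\mathcal H_i=\lambda(\lambda-\beta_i\kappa\p_y^2)^{-1}$ with Dirichlet conditions, and let $\mathcal H^N_i$ be its Neumann counterpart. Each is the convolution of the odd, respectively even, extension with a kernel of integral one. Since $|\arg\lambda|\le2\pi/3$, this kernel and $\mathfrak d$ times its derivative are bounded by $C\mathfrak d^{-1}e^{-c|y|/\mathfrak d}$. By \eqref{conv},
\[
u_\pl=-\frac{ik}{\e\lambda}\mathcal H_1p+u^\flat,\qquad\theta=\frac25\mathcal H_4p+\theta^\flat,\qquad\Lambda\|(u^\flat,\theta^\flat)\|+h\Lambda^{1/2}\|\p_y(u^\flat,\theta^\flat)\|\lesssim N_{\rm f},
\]
where $u^\flat$ and $\theta^\flat$ depend only on the data. With $\varpi^2=\frac35\e^2\lambda^2+|k|^2$, the other two equations become
\begin{equation}\label{ac}
\p_y(\e\lambda w)+\varpi^2p=f^\flat+\mathcal Kp,\qquad\e\lambda w+\p_yp=\e E_3,\qquad w(\pm1)=0 .
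\end{equation}
Here
\[
\mathcal Kp=|k|^2(1-\mathcal H_1)p-\tfrac25\e^2\lambda^2(1-\mathcal H_4)p,\qquad f^\flat=\e\lambda(\e E_0+\e\lambda\theta^\flat-ik\cdot u^\flat),
\]
and $\|f^\flat\|\lesssim\e\Xi N_{\rm f}$.

\textbf{Step 2. The acoustic Green's function.} On $\R/4\Z$, the Green's function of $\varpi^2-\p_y^2$ is
\[
\mathsf G(y)=\frac{\cosh(\varpi(2-|y|))}{2\varpi\sinh2\varpi},\qquad|y|\le2,\quad\re\varpi\ge0 .
\]
The rays of $\mathcal G$ meet the imaginary axis only at $\pm i\sqrt3\lambda_k$. Let $k\ne0$. At those two points $\varpi^2\ge\frac{11}{20}|k|^2$. The unit vectors in the directions $(\e\lambda,|k|)$ thus lie in a compact set, independent of $\e$, on which $\varpi^2\notin(-\infty,0]$. This includes the limiting directions $(e^{2\pi ij/3},0)$. Hence $\re\varpi\sim|\varpi|\sim\Xi$.

Let $k=0$. Then $\varpi=\pm\sqrt{3/5}\,\e\lambda$ and $|\varpi|\sim\Xi$. We have $\re\varpi\ge c|\varpi|-C$, and $\varpi$ is imaginary only when $|\varpi|^2\le9/20<(\pi/2)^2$. So $\varpi$ keeps a fixed distance from the nonzero roots of $\sinh2\varpi$.

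In both cases $|\sinh2\varpi|\gtrsim\min(1,\Xi)e^{2\re\varpi}$, and therefore
\begin{equation}\label{G}
|\mathsf G|\lesssim\Xi^{-2}\tilde\Xi e^{-c\Xi|y|},\qquad|\mathsf G'|\lesssim e^{-c\Xi|y|}.
\end{equation}
Put $\tn p=\Xi\|p\|+\|\p_yp\|$. Since $\varpi^2\mathsf G-\mathsf G''$ is the Dirac mass, \eqref{conv} and \eqref{G} give
\begin{equation}\label{G2}
\tn{\mathsf G*f}\lesssim\Xi^{-1}\|f\|,\qquad\tn{\mathsf G'*f}\lesssim\|f\| .
\end{equation}
Extend $p$ and $f^\flat+\mathcal Kp$ evenly, and $w$ and $E_3$ oddly. Then \eqref{ac} is equivalent to
\begin{equation}\label{peq}
p=\mathsf G*f^\flat-\e\mathsf G'*E_3+\mathsf G*\mathcal Kp .
\end{equation}

\textbf{Step 3. Contraction.} We show that $\tn{\mathsf G*\mathcal Kp}\lesssim\tilde\Xi\mathfrak d\,\tn p$. Let $q=\mathcal H_i^Np$. Then $\tn q\lesssim\tn p$ and $\|p-q\|\lesssim\mathfrak d\|\p_yp\|$, so the part $p-q$ of $(1-\mathcal H_i)p$ is handled by \eqref{G2}.

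The other part, $q-\mathcal H_ip$, solves the homogeneous heat resolvent equation with boundary values $q(\pm1)$. It is bounded by $C\sum_\pm|q(\pm1)|e^{-c|y\mp1|/\mathfrak d}$. By \eqref{G},
\[
\tn{\Xi^2\mathsf G*(q-\mathcal H_ip)}\lesssim\Xi\tilde\Xi\mathfrak d\sum_\pm|q(\pm1)|\,\|e^{-c\Xi|y\mp1|}\|\lesssim\Xi\tilde\Xi\mathfrak d\sum_\pm|q(\pm1)|\Big(1+\frac{h+\tilde\Xi^{-1}}\omega\Big).
\]
Now $h|q(\pm1)|\lesssim\|q^*\|_{L^1}$ and $|q(\pm1)|\lesssim\tilde\Xi\|q\|_{L^1}+\|\p_yq\|_{L^1}$. So the right side is at most $C\tilde\Xi\mathfrak d\,\tn q$, as claimed.

Thus \eqref{peq} has a unique solution, and $\tn p\lesssim\e N_{\rm f}$. The bounds on $w$ follow from \eqref{ac}. Those on $u_\pl$ and $\theta$ follow from Step 1 and \eqref{fl}, since $\Lambda\le\Xi/\e$.

\textbf{Step 4. Analyticity in $s$.} Add the unknowns $\tau_i=\eta_i\kappa\p_yU_i-R_i$. Then \eqref{fl} is a first order system $\mathsf A\p_y\mathsf u+\mathsf B\mathsf u=(E,R)$ with constant matrices. The estimate just proved bounds $\mathsf B\mathsf u$ by $CN_{\rm f}$ in the norm that defines $N_{\rm f}$. By \eqref{ds}, for real $s$,
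\[
\mathsf A\p_y\mathsf u_s+\mathsf B\mathsf u_s=(1+s\varphi')(E,R)_s-s\varphi'\mathsf B\mathsf u_s,
\]
with the same boundary conditions. Since $|\varphi'|\le1$, a Neumann series solves this problem uniquely for complex $|s|<\sigma\varrho$. The solution is holomorphic in $s$ and obeys the same estimate.
\end{proof}

We now combine the fluid and the kinetic solvers.

\begin{proposition}\label{prop:lin}
There are absolute constants $\varrho,c_0>0$ with the following property. For $\zeta\in\mathcal G$ with $\kappa\Lambda\le c_0$, there is a linear map $(E,G)\mapsto W$, continuous in $\zeta$, such that \eqref{WBC} holds and
\[
\mathcal L_\zeta W=\mathcal M(E)+G,\qquad\|W\|_X\lesssim\|(E,G)\|_Y .
\]
\end{proposition}

\begin{proof}
Normalize $\|(E,G)\|_Y=1$ and put $\alpha=\e h\Lambda^{-1/2}$. We choose first $b$, then $\varrho$ and $c_0$. Implicit constants in this proof do not depend on $b$. By a geometric series, it suffices to solve the equation up to an error of $Y$-norm at most $\frac12$.

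\textbf{Step 1. Reduction to $\PP G=0$.} Choose $e_j\in v_3\ker L$ with $\langle v_3e_j,\psi_i\rangle=\delta_{ij}$. The function $g_0=\e\sum_jZ_je_j$ vanishes at the walls and has $X$-norm $O(1)$. The moments of $\mathcal L_\zeta(0,g_0)$ are $\p_yZ_j$, and its $Y$-norm is $O(1)$. After subtracting it, we may assume $\PP G=0$. Then $S=(\e h)^2G$ satisfies $\|S\|_\sigma\lesssim\alpha$.

\textbf{Step 2. The kinetic part.} For numbers $c_i^\pm$ to be chosen, let $g_1$ solve \eqref{pen}. Put $R_j=\e^{-1}\langle v_3g_1,\psi_j\rangle$ for $0\le j\le4$. Then
\begin{equation}\label{R}
\e\ell\,\p_yR_j=-b\langle g_1,\psi_j\rangle,\qquad R_0(\pm1)=0 .
\end{equation}
For real $s$, the function $(g_1)_s$ solves \eqref{pen} with the source
\[
(1+s\varphi')S_s-s\varphi'(L+b\PP)(g_1)_s .
\]
By \eqref{pen1} and a Neumann series, it extends holomorphically to $|s|<\sigma\varrho$ if $\varrho$ is small in terms of $b$. The second part of the source changes the solution by at most $C_b\varrho(\alpha+\|\mathcal C\|)$. To the first part we apply \eqref{pen2}. For small $\varrho$ we obtain
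\begin{equation}\label{g1}
\|g_1\|_\sigma\lesssim b^{-3/4}\alpha+b^{-1/4}\|\mathcal C\|,\qquad\e\|R_i\|_\sigma\lesssim b^{-1/4}\alpha+b^{1/4}\|\mathcal C\|\quad(i\in\D).
\end{equation}

\textbf{Step 3. The fluid part.} Solve \eqref{fl} with these $R_i$ and the given $E$, and set $\xi=w/\lambda$. By \eqref{g1},
\[
N_{\rm f}\lesssim b^{-1/4}+b^{1/4}\|\mathcal C\|/\alpha .
\]
By \eqref{R} and Lemma \ref{lem:fl}, $\p_yU_i$ is Lipschitz. We require that $c_i^\pm=\ell\p_yU_i(\pm1)$. The right side is an affine function of $c$, and
\[
\big\|\ell\p_yU_i(\pm1)e^{-|y\mp1|/h}\big\|\le\ell\|(\p_yU_i)^*\|\lesssim\alpha N_{\rm f}.
\]
The same bounds with zero data show that its linear part has norm $O(b^{1/4})$ for the norm $\|\mathcal C\|$ on $\C^6$. For small $b$ there is a unique fixed point, and for it
\begin{equation}\label{g2}
\|\mathcal C\|\lesssim b^{-1/4}\alpha,\qquad N_{\rm f}\lesssim b^{-1/4},\qquad\|g_1\|_\sigma\lesssim b^{-3/4}\alpha .
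\end{equation}

\textbf{Step 4. The error.} Define
\[
g=g_1-\e(R_0\psi_3+R_3\psi_0)-\ell\sum_{i\in\D}\p_yU_i\,\chi_i .
\]
It satisfies the diffuse boundary condition, by \eqref{R} and the choice of $c$. By \eqref{eta}, the flux $\e^{-1}\langle v_3g,\psi_j\rangle$ vanishes for $j=0,3$ and equals $R_j-\eta_j\kappa\p_yU_j$ for $j\in\D$. So \eqref{fl} says exactly that $\PP\mathcal L_\zeta W=\mathcal M(E)$. Using \eqref{pen} and $L\chi_i=v_3\psi_i$, we find
\[
(\e h)^2\big(\mathcal L_\zeta W-\mathcal M(E)-G\big)=-\IP v_3\Big\{\e\ell(\p_yR_0\,\psi_3+\p_yR_3\,\psi_0)+\ell^2\sum_{i\in\D}\p_y^2U_i\,\chi_i\Big\}.
\]
Here $\eta_i\ell^2\p_y^2U_i=\e\ell\,\p_yR_i+\e\ell\,\p_y(\eta_i\kappa\p_yU_i-R_i)$. By \eqref{R}, \eqref{g2} and Lemma \ref{lem:fl}, the $Y$-norm of the error is at most
\[
C\alpha^{-1}\big(b\|g_1\|_\sigma+(\e h)^2N_{\rm f}\big)\lesssim b^{1/4}+(\kappa\Lambda)^{1/2}b^{-1/4}.
\]
This is below $\frac12$ when $b$ and then $c_0$ are small. Since $h\le\sqrt{c_0}$, the hypothesis of Proposition \ref{prop:pen} also holds. The same bounds give $\|W\|_X\lesssim b^{-3/4}$.
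\end{proof}

\subsection{Nonlinear estimates}

\begin{lemma}\label{lem:nl}
Let $\mathsf M\ge1$ and $\frac12\le\sigma'<\sigma\le1$ with $\sigma-\sigma'=\mathsf M/\n$. Suppose that $W$ and $W'$ have $\bar X_\sigma$-norm at most $\delta'$, where $\delta'$ is small. Then
\[
\|\mathcal N(W+W')-\mathcal N(W)-\mathcal LW'\|_{Y_{\sigma'}}\lesssim(\delta'+\mathsf M^{-1/2})\|W'\|_{X_\sigma}.
\]
\end{lemma}

\begin{proof}
By \eqref{scales},
\begin{equation}\label{loss}
h(\sigma-\sigma')^{-1/2}\le\mathsf M^{-1/2},\qquad\e h(\sigma-\sigma')^{-1}\le\mathsf M^{-1}.
\end{equation}
Put $V=(\p_t\xi,\nabla_\pl\xi,\p_y\xi,u_\pl,\theta,p)$. The $X_\sigma$-norm controls
\[
V\text{ in }A^1_\sigma,\qquad\e^{-1}(\nabla_\pl p,\p_yp)\text{ in }A^0_\sigma,\qquad h\p_y(u_\pl,\theta)\text{ and }(\e h)^{-1}g\text{ in }A^{1/2}_\sigma .
\]
By Lemma \ref{lem:sp}(1), power series in $V$ converge in $\bar A^1_\sigma$. We show that each term of $\mathcal N-\mathcal L$ is a convergent series of bounded multilinear expressions, which either starts at degree two or carries a factor $\mathsf M^{-1/2}$. In each product, any one factor can take the norm with $\omega$ while the others take the barred norm. The lemma then follows by taking differences. By \eqref{N} and \eqref{Lin} there are five terms.

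\textit{(1) $\mathcal M(E(W)-E^{\rm lin}W)$.} Its components are sums of the following quantities:
\begin{itemize}
\item derivatives in $(t,x_\pl)$ of power series in $V$ that start at degree two;
\item $\e^{-1}(\p_y\xi\,\nabla_\pl p-\nabla_\pl\xi\,\p_yp)$ and $\p_yp\,\p_t\xi+p\,\p_t\p_y\xi$;
\item $\e^{-1}\nabla_\pl\cdot(\p_y\xi\,u_\pl)$, in $E_0$ only.
\end{itemize}
The first two kinds are quadratic in $A^0_\sigma$. The last is quadratic in $Y_\sigma$, by the remark before Lemma \ref{lem:sp}.

\textit{(2) $\IP\big(\mathcal Tm-\e^{-1}\sum_{i\in\D}\p_yU_i\,v_3\psi_i\big)$.} We must bound $\e h$ times this in $A^{1/2}_{\sigma'}$. Use the first form of \eqref{T}. The terms with $\p_tm$ and $\nabla_\pl m$ cost $h\|m\|_{A^{3/2}_{\sigma'}}$, which carries $\mathsf M^{-1/2}$ by \eqref{loss}. Expand $\p_ym$ by the chain rule, using
\[
\p_yu_3=\p_t\p_y\xi+u_\pl\cdot\nabla_\pl\p_y\xi+\p_yu_\pl\cdot\nabla_\pl\xi .
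\]
The function $\p_yp$ and the first two terms here are bounded in $A^0_\sigma$. After multiplication by $h$ they carry $\mathsf M^{-1/2}$ in $A^{1/2}_{\sigma'}$. What remains is $h\p_yU_i$, $i\in\D$, times a power series in $V$ that vanishes at $V=0$. This is quadratic.

\textit{(3) $\p_t(Jg)+\e^{-1}v_\pl\cdot\nabla_\pl(Jg)$.} The $\PP$ part costs $\e^{-1}\|Jg\|_{A^1_{\sigma'}}$, and the $\IP$ part costs $h\|Jg\|_{A^{3/2}_{\sigma'}}$. By \eqref{loss}, both are at most $C\mathsf M^{-1/2}(\e h)^{-1}\|Jg\|_{A^{1/2}_\sigma}$.

\textit{(4) $-\e^{-1}\p_y(ag)$.} We place this term in $G$, with $Z_j=-\e^{-1}\langle ag,\psi_j\rangle$. The coefficients of $a$ vanish at the walls, as required, and $h^{-1}Z$ is quadratic in $A^{1/2}_\sigma$. The linear growth of $a$ in $v$ is absorbed by $|\cdot|_{\w/\nu}$. For a coefficient of $a$ we have $|a_s|/\varphi\lesssim(\p_ya_s)^*+|a_s|/h$. By \eqref{ds} and Cauchy's estimate in $s$,
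\[
h\|\p_y(ag)\|_{A^{1/2}_{\sigma'}}\lesssim\big(h\|\p_ya\|_{A^{1/2}_{\sigma'}}+\|a\|_{A^{1/2}_{\sigma'}}\big)\,\frac{\|g\|_{A^{1/2}_\sigma}}{\sigma-\sigma'} ,
\]
where either factor may be barred. Both factors are controlled by the norm of $W$, by \eqref{loss}. So this term is quadratic.

\textit{(5) $(\e h)^{-2}\big(\p_y\xi\,Lg-\e J\Gamma(2m+g,g)\big)$.} Its $\PP$ part vanishes. By \eqref{facts}, $\e h$ times this term is quadratic in $A^{1/2}_\sigma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:app}}

\textbf{Step 1. The first approximation.} Let $\mathcal S^+$ and $\mathcal S^-$ denote convolution in $y$ of the even and odd extensions with the Gaussian of variance $h^2$. Define
\[
W_0=(\xi_0,u_{0\pl},\theta_0,p_0,0):=(\mathcal S^-\xi_E,\ \mathcal S^-u_{E\pl},\ \mathcal S^-\theta_E,\ \mathcal S^+p_E,\ 0).
\]
It satisfies \eqref{WBC} and is entire in $y$. Moreover $\p_y\xi_0=\mathcal S^+\p_y\xi_E$ and $\p_yp_0=\mathcal S^-\p_yp_E$. At the point $y+s\varphi(y)$, $|s|\le1$, the Gaussian kernel and $h$ times its derivative are bounded by $Ch^{-1}e^{-|y-y'|^2/(4h^2)}$. Lemma \ref{lem:sp}(3) gives $\|W_0\|_{\bar X_1}\lesssim\delta$.

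We claim that
\begin{equation}\label{S0}
\|\mathcal N(W_0)\|_{Y_1}\lesssim\delta .
\end{equation}
Fix $(t,x_\pl)\in D_{r/2}$ and put
\[
\mathfrak o(y)=\delta\big(h+\e_I+e^{-(1-|y|)/h}\big)+\frac1{h^2}\iint_{I\times I}e^{-\frac{|y-y'|+|y-y''|}{2h}}|V_E(y')-V_E(y'')|\dd y'\dd y'' .
\]
Then $\mathfrak o^*=\mathfrak o$, and $\|\mathfrak o\|\lesssim\delta$ by \eqref{omega}. Let $f$ be a component of $V_E$ or of $J_Eu_{E\pl}$. The kernel has integral one, so
\begin{equation}\label{osc}
\frac1h\int_{I\cap(y-h,y+h)}|(\mathcal S^\pm f)_s(y)-f(y'')|\dd y''+h|(\p_y\mathcal S^\pm f)_s(y)|\lesssim\mathfrak o(y).
\end{equation}
The term $\delta e^{-(1-|y|)/h}$ accounts for the reflected part of the convolution.

In case (C), each $E_j$ is a holomorphic function of the list $V_E$, and it vanishes at $V_E(y'')$ for almost every $y''$. The corresponding list for $W_0$ is obtained by applying $\mathcal S^\pm$ to each component. So \eqref{osc} gives $|E_j(W_0)_s|\lesssim\mathfrak o$.

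In case (I), the same argument applies to $E_1,\dots,E_4$ and to the last two terms of $E_0$. Indeed, these are holomorphic functions of the list, uniformly in $\e$, and they are $O(\e\delta)$ at $V_E(y'')$. Since $\p_tJ_0=\mathcal S^+\p_tJ_E$, the first term of $E_0(W_0)$ equals
\[
\e^{-1}\nabla_\pl\cdot\big(J_0u_{0\pl}-\mathcal S^+(J_Eu_{E\pl})\big),
\]
and the bracket is $O(\mathfrak o)$ by \eqref{osc}.

In both cases, the first form of \eqref{T} and \eqref{osc} give $\e h|(\mathcal Tm)_s|_{\w/\nu}\lesssim\mathfrak o$ for $W_0$. Now Lemma \ref{lem:sp}(3) yields \eqref{S0}.

\textbf{Step 2. Iteration.} Let $\sigma_j=1-j\mathsf M/\n$ for $0\le j\le j_*:=\lfloor\n/(2\mathsf M)\rfloor$. Suppose that we have a real $W_j$ with $\|W_j\|_{\bar X_{\sigma_j}}\le\delta'$, and let $S_j=\mathcal N(W_j)\in Y_{\sigma_j}$. Represent $S_j$ on $\mathcal G$ by Lemma \ref{lem:rays}. Split it as $S^{\rm lo}+S^{\rm hi}$ according to whether $\kappa\Lambda\le c_0$ or not. Applying Proposition \ref{prop:lin} to each coefficient of $S^{\rm lo}$, we obtain $W_j'$ with
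\[
\mathcal LW_j'=-S^{\rm lo},\qquad\|W_j'\|_{X_{\sigma_j}}\lesssim\|S_j\|_{Y_{\sigma_j}} .
\]
Since $\sigma_j-\sigma_{j+1}\ge\mathsf M\kappa$ and $H\ge r_0(\Lambda-1)$,
\[
\|S^{\rm hi}\|_{Y_{\sigma_{j+1}}}\lesssim e^{-r_0c_0\mathsf M}\|S_j\|_{Y_{\sigma_j}} .
\]
The norms and $\mathcal L$ are invariant under $f(t)\mapsto\overline{f(\bar t)}$. By averaging we may therefore take $S^{\rm lo}$, $S^{\rm hi}$ and $W_j'$ real. Put $W_{j+1}=W_j+W_j'$. Then
\[
S_{j+1}=S^{\rm hi}+\mathcal N(W_j+W_j')-\mathcal N(W_j)-\mathcal LW_j' ,
\]
and Lemma \ref{lem:nl} gives
\[
\|S_{j+1}\|_{Y_{\sigma_{j+1}}}\le C\big(e^{-r_0c_0\mathsf M}+\delta'+\mathsf M^{-1/2}\big)\|S_j\|_{Y_{\sigma_j}}\le\tfrac12\|S_j\|_{Y_{\sigma_j}} .
\]
Here $\mathsf M$ is large and $\delta'$ is small, both in terms of $r$ only. By \eqref{S0}, $\sum_j\|W_j'\|_{X_{\sigma_j}}\lesssim\delta$. So the induction continues up to $j_*$ if $\delta_0\ll\delta'$.

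\textbf{Step 3. Conclusion.} Take $W=W_{j_*}$. Then \eqref{app1} holds with $c_*=\log2/(2\mathsf M)$. Also $\|W-W_0\|_{X_{1/2}}\lesssim\delta$, which bounds the $L^1(I)$ norms of the differences between $W$ and $W_0$ by $C\delta\omega$. By \eqref{omega}, $\|\mathcal S^\pm f-f\|_{L^1(I)}\lesssim\delta\omega$ for each component $f$ of $V_E$. Together these give \eqref{app2}. \qed

\section{Main theorem}\label{sec:main}

Before the full statement of Theorem \ref{informal}, we construct laminated flows. Let $\mathfrak B$ be $L^\infty(I)$ or $BV(I)$. We call real data $(u_{in},\theta_{in})$ \textit{admissible} if, for some $r_{in}>0$, their Fourier coefficients in $x_\pl$ satisfy
\begin{equation}\label{data}
\sum_{k\in\Z^2}e^{r_{in}|k|}\|(u_{in},\theta_{in})_k\|_{\mathfrak B}<\infty,\qquad\nabla\cdot u_{in}=0,\qquad u_{in}\cdot n=0\ \text{ on }\p\Omega .
\end{equation}

\begin{lemma}[Existence of laminated flows]\label{lem:exist}
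Let $(u_{in},\theta_{in})$ be admissible.
\begin{enumerate}
\item There is a laminated flow of type (I) with $(\xi,u,\theta)|_{t=0}=(0,u_{in},\theta_{in})$.
\item For all small $\beta>0$ there is a laminated flow of type (C), with radius independent of $\beta$, of the form
\[
(\xi,u_\pl,\theta,\Pi)=\beta\,(t\,u_{in,3},\ u_{in,\pl},\ \theta_{in},\ 0)+O(\beta^2).
\]
The error is measured in the norm of Definition \ref{def:lam}.
\end{enumerate}
Both flows have bounded variation if $\mathfrak B=BV(I)$.
\end{lemma}

\begin{proof}
Note that $\mathfrak B$ is an algebra, and that \eqref{conv} and \eqref{G2} hold in $\mathfrak B$.

(1) Let $\mathfrak B_r$ be the algebra with the norm in \eqref{data}, with $r$ in place of $r_{in}$. Write $\nabla=(\nabla_\pl,\p_y)$, and let $\mathbb Q$ be the orthogonal projection onto gradients. On the mode $k=0$ we have $\mathbb Qf=(0,0,f_3)$. On the other modes, $\mathbb Qf=-\nabla(\mathsf G*(ik\cdot f_\pl)+\mathsf G'*f_3)$ with $\varpi=|k|$. So $\mathbb Q$ is bounded on $\mathfrak B_r$, uniformly in $r$.

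Take $(u,\theta,\mathsf b,J)$ as unknowns, where $\mathsf b$ stands for $\nabla_\pl\xi$, with $(\mathsf b,J)=(0,1)$ at $t=0$. Put $w=u_3-u_\pl\cdot\mathsf b$ and define a matrix $A$ by $Au=(Ju_\pl,w)$. Consider
\[
\p_t\mathsf b=\nabla_\pl w,\qquad\p_tJ=-\nabla_\pl\cdot(Ju_\pl),\qquad D_t\theta=0,\qquad D_tu=-J^{-1}A^{\mathsf T}\nabla\Pi,
\]
where
\[
\nabla\Pi:=\big[1+\mathbb Q(J^{-1}AA^{\mathsf T}-\mathrm{Id})\big]^{-1}\mathbb Q\big((\p_tA)u-A(u_\pl\cdot\nabla_\pl)u\big),
\]
and $\p_tA$ is read from the first two equations. Near the initial data the inverse is a Neumann series. The right sides are then holomorphic in the unknowns and linear in their $x_\pl$-derivatives. They are therefore Lipschitz from a ball of $\mathfrak B_r$ to $\mathfrak B_{r'}$, with constant $C/(r-r')$. Under this hypothesis the abstract Cauchy--Kovalevskaya theorem \cite{Nir,Ni77} gives a solution that is holomorphic in $|t|<r$ with values in $\mathfrak B_r$, for some $r>0$.

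By the choice of $\nabla\Pi$ we have $\p_t\mathbb Q(Au)=0$. Hence $\p_yw=-\nabla_\pl\cdot(Ju_\pl)$ and $w(\pm1)=0$ for all $t$. It follows that $\xi=\int_0^tw$ satisfies $\nabla_\pl\xi=\mathsf b$, $1+\p_y\xi=J$, \eqref{u3} and the boundary condition. Since $\xi$ and $\p_y\xi$ vanish at $t=0$, they are at most $\frac12$ after decreasing $r$. (For flows of type (I) we impose the bound $\frac12$ of Definition \ref{def:lam} on these two functions only. The others become small by the scaling \eqref{resc} below.)

(2) Let $\e=1$ and $r=\min(1,r_{in})$. Use \eqref{quot} with $\sigma=1$ and the coefficient norms
\[
\Lambda^2\|\xi\|_{\mathfrak B}+\Lambda\|(\p_y\xi,u_\pl,\theta,p)\|_{\mathfrak B}+\|\p_yp\|_{\mathfrak B}\qquad\text{and}\qquad\|E\|_{\mathfrak B},
\]
keeping only the boundary condition for $\xi$. For every $\zeta\in\mathcal G$, Steps 1 and 2 of the proof of Lemma \ref{lem:fl}, with $\kappa=0$, $\mathcal H_i=1$ and $\mathcal K=0$, give a bounded inverse of $E^{\rm lin}$. By the proof of Lemma \ref{lem:rays}, $E^{\rm lin}$ can therefore be solved with a uniform bound. By part (1) of the proof of Lemma \ref{lem:nl}, $E-E^{\rm lin}$ is quadratic between these two spaces, with no loss in $\sigma$.

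The leading term in the statement lies in the kernel of $E^{\rm lin}$, so its residual is $O(\beta^2)$. The iteration in the proof of Theorem \ref{thm:app} can now be run indefinitely with $\sigma_j=1$, and it converges to an exact solution. This solution is bounded and holomorphic on $D_{r_0}$ because $H\ge r_0(|\lambda|+|k|)$.
\end{proof}

For example, take $u_{in}=(-\operatorname{sgn}(x_3)\sin x_1,\ 0,\ -(1-|x_3|)\cos x_1)$. The compressible flow in (2) then has a vortex sheet on $x_3=-\beta t\cos x_1+O(\beta^2)$, across which $u_1$ jumps by $-2\beta\sin x_1+O(\beta^2)$. Admissible data need no symmetry and may have infinitely many such jumps.

For $1\le q<\infty$ write $\|f\|_{q,\w}=\big\||f|_\w\big\|_{L^q(\Omega)}$. This norm dominates that of $L^q(\Omega\times\R^3)$.

\begin{theorem}[Main Theorem]\label{main}
Let $\Omega=\T^2\times(-1,1)$.

\textup{(1) Compressible limit.} For each $r\in(0,1]$ there is $\delta_*>0$ with the following property. Consider a laminated flow of type (C), of radius $r$ and size at most $\delta_*$, and let $M_E(t,x,v)$ be its Maxwellian. For $\e=1$ and all small $\kappa$ there is a solution $F\ge0$ of \eqref{B}, \eqref{BC} on $[0,T]$, $T=r/40$, such that for every $1\le q<\infty$
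\begin{equation}\label{conv1}
\sup_{0\le t\le T}\Big\|\frac{F-M_E}{\sqrt\mu}\Big\|_{q,\w}\longrightarrow0\qquad\text{as }\kappa\to0 .
\end{equation}
If the flow has bounded variation, the left side is $O(\kappa^{1/(2q)})$.

\textup{(2) Incompressible limit.} Let $(u_{in},\theta_{in})$ satisfy \eqref{data} with $\mathfrak B=L^\infty(I)$. Let $(u_E,\theta_E)$ be the solution of \eqref{IE} given by Lemma \ref{lem:exist}. For each $\mathfrak C>0$ there is $T>0$ with the following property. For all small $\e$ and $\kappa$ with $\e\ge e^{-\mathfrak C/\kappa}$ there is a solution $F\ge0$ of \eqref{B}, \eqref{BC} on $[0,T]$ such that for every $1\le q<\infty$
\begin{equation}\label{conv2}
\sup_{0\le t\le T}\Big\|\frac{F-\mu}{\e\sqrt\mu}-\Big(u_E\cdot v+\theta_E\frac{|v|^2-5}2\Big)\sqrt\mu\Big\|_{q,\w}\longrightarrow0\qquad\text{as }\e,\kappa\to0 .
\end{equation}
If \eqref{data} holds with $\mathfrak B=BV(I)$, then for a possibly smaller $T$ the left side is $O((\sqrt\kappa+\e)^{1/q})$.

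\textup{(3)} In both cases there is $c>0$ such that the conclusions persist when $F|_{t=0}$ is replaced by any $F_{in}\ge0$ with $\big|F_{in}-F|_{t=0}\big|\le\e e^{-c\n}\sqrt\mu/\w$.
\end{theorem}

\begin{proof}
\textbf{Step 1. Small flows.} Consider a laminated flow of either type with small size $\delta$. Let $c_*$ and $W$ be given by Theorem \ref{thm:app}, assume \eqref{range}, and let $T=r_0/4$. The interval $[-T,T]$ lies well inside $\frac12\Delta$. So on it, \eqref{app1} bounds each quantity in the $X$-norm together with its derivatives in $(t,x_\pl)$. In particular $|J-1|\lesssim\delta$, and $g$ is Lipschitz up to the walls when $v_3\ne0$. Since $\Xi\le2\Lambda$, we also have
\[
|\mathcal N(W)|_{\w/\nu}\lesssim(\e h)^{-1}\delta e^{-c_*\n}.
\]
Thus $f^a=m+g$, written in the variables $(t,x)$, satisfies \eqref{hyp} with $C\delta$ in place of $\delta$. Theorem \ref{thm:rem} applies to $F_{in}=\max(F^a(0),0)$, and to all nonnegative data within $\e d\sqrt\mu/\w$ of it. It gives solutions $F=\mu+\e\sqrt\mu f\ge0$ with
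\begin{equation}\label{near}
|f-m(p,u,\theta)|_\w\lesssim\e h .
\end{equation}

It remains to compare $U=(p,u,\theta)$ with $U_E=(p_E,u_E,\theta_E)$ at the same point $x$. Fix $(t,x_\pl)$ and define $\Psi:I\to I$ by $\Psi+\xi_E(\Psi)=y+\xi(y)$. By \eqref{app2} and the smallness of $\delta$, we have $|\Psi(y)-y|\le\omega$ and $\frac12\le\Psi'\le2$. Compare both $U_E(y)$ and $U_E(\Psi(y))$ with $U_E(y')$, and average over $|y'-y|\le\omega$. With \eqref{app2} this gives
\[
\int_I|U(y)-U_E(\Psi(y))|\dd y\lesssim\omega+\frac1\omega\iint_{|y-y'|\le2\omega}|U_E(y)-U_E(y')|\dd y\dd y' .
\]
The right side tends to zero with $\omega$, uniformly in $(t,x_\pl)$. It is $O(\omega)$ for a flow of bounded variation. By \eqref{near}, the same is true of $\|f-m(U_E)\|_{1,\w}$. Since $|f-m(U_E)|_\w$ is bounded, interpolation gives the estimates for all $q<\infty$.

In case (C) this is \eqref{conv1}. In case (I) we have $m(U_E)=u_E\cdot v\sqrt\mu+\theta_E\psi_4+O(\e)$, which gives \eqref{conv2} for small flows.

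\textbf{Step 2. Incompressible flows of any size.} Let the flow of Lemma \ref{lem:exist}(1) have radius $r$. For $0<\beta<1$,
\begin{equation}\label{resc}
t'\longmapsto(\xi_E,\ \beta u_{E\pl},\ \beta\theta_E,\ \beta^2\Pi_E)(\beta t')
\end{equation}
is again a flow of type (I) and radius $r$. Its size is $O(\beta)$, because $\xi_E$ vanishes at $t=0$. Under $t=\beta t'$, equation \eqref{B} keeps its form, with $(\e,\kappa)$ replaced by $(\e/\beta,\beta\kappa)$. The fluctuation is multiplied by $\beta$, in agreement with \eqref{resc}.

The constant $c_*$ depends only on $r$. Fix $\beta\le c_*/(120\mathfrak C)$ so small that Step 1 applies to \eqref{resc}. If $e^{-\mathfrak C/\kappa}\le\e\le\beta$, the new parameters satisfy \eqref{range}. This proves (2) with $T=\beta r/40$. The rescaling changes $\n$ by a bounded factor, so (3) follows from Step 1 in both cases.
\end{proof}

\begin{remark}
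The power $\kappa^{1/(2q)}$ is exact for these solutions. By \eqref{near} and \eqref{hyp}, $f$ is uniformly close to $m(p,u,\theta)$, where $(u,\theta)$ vanishes on the walls and has Lipschitz constant $O(\kappa^{-1/2})$. Suppose the Euler flow has bounded variation, and $(u_E,\theta_E)$ has a jump or a nonzero boundary trace. Then the error is bounded below on a layer of thickness $c\sqrt\kappa$.
\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{BK} G.-C. Bae, C. Kim, Quantitative closure analysis toward ideal fluids, arXiv:2603.14671.
\bibitem{BGP} C. Bardos, F. Golse, L. Paillard, The incompressible Euler limit of the Boltzmann equation with accommodation boundary condition, Commun. Math. Sci. 10 (2012).
\bibitem{BP} D. Benedetto, M. Pulvirenti, From vortex layers to vortex sheets, SIAM J. Appl. Math. 52 (1992).
\bibitem{Caf} R. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, Comm. Pure Appl. Math. 33 (1980).
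\bibitem{CLS} R. Caflisch, M. C. Lombardo, M. Sammartino, Vortex layers of small thickness, Comm. Pure Appl. Math. 73 (2020).
\bibitem{CJK} Y. Cao, J. Jang, C. Kim, Passage from the Boltzmann equation with diffuse boundary to the incompressible Euler equation with heat convection, arXiv:2104.02169.
\bibitem{CKK} M. Choe, M.-J. Kang, C. Kim, Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks, arXiv:2605.24392.
\bibitem{DEL} A. De Masi, R. Esposito, J. Lebowitz, Incompressible Navier--Stokes and Euler limits of the Boltzmann equation, Comm. Pure Appl. Math. 42 (1989).
\bibitem{EFM2} A. Enciso, A. J. Fern\'andez, D. Meyer, Desingularization of vortex sheets for the 2D Euler equations, arXiv:2505.18655.
\bibitem{EFM3} A. Enciso, A. J. Fern\'andez, D. Meyer, Vortex-sheet desingularization for three-dimensional ideal fluids, arXiv:2607.19233.
\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim, R. Marra, Stationary solutions to the Boltzmann equation in the hydrodynamic limit, Ann. PDE 4 (2018).
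\bibitem{Fok} A. S. Fokas, Two-dimensional linear partial differential equations in a convex polygon, Proc. R. Soc. Lond. A 457 (2001).
\bibitem{Guo02} Y. Guo, The Vlasov--Poisson--Boltzmann system near Maxwellians, Comm. Pure Appl. Math. 55 (2002).
\bibitem{Guo10} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, Arch. Ration. Mech. Anal. 197 (2010).
\bibitem{GHW} Y. Guo, F. Huang, Y. Wang, Hilbert expansion of the Boltzmann equation with specular boundary condition in half-space, arXiv:2008.07705.
\bibitem{GJJ} Y. Guo, J. Jang, N. Jiang, Acoustic limit for the Boltzmann equation in optimal scaling, Comm. Pure Appl. Math. 63 (2010).
\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang, T. Yang, The limit of the Boltzmann equation to the Euler equations for Riemann problems, arXiv:1109.6751.
\bibitem{HWY} F. Huang, Y. Wang, T. Yang, Hydrodynamic limit of the Boltzmann equation with contact discontinuities, Comm. Math. Phys. 295 (2010).
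\bibitem{JK} J. Jang, C. Kim, Incompressible Euler limit from Boltzmann equation with diffuse boundary condition for analytic data, arXiv:2005.12192.
\bibitem{JLT} N. Jiang, Y.-L. Luo, S. Tang, Compressible Euler limit from Boltzmann equation with Maxwell reflection boundary condition in half-space, arXiv:2101.11199.
\bibitem{JWWZ} N. Jiang, C. Wang, Y. Wu, Z. Zhang, Incompressible Euler limit from the Boltzmann equation with Maxwell reflection boundary condition in the half-space, arXiv:2506.18420.
\bibitem{KL} C. Kim, J. La, Vorticity convergence from Boltzmann to 2D incompressible Euler equations below Yudovich class, arXiv:2206.00543.
\bibitem{KN} C. Kim, T. T. Nguyen, Validity of Prandtl's boundary layer from the Boltzmann theory, arXiv:2410.16160.
\bibitem{Nei} A. I. Neishtadt, The separation of motions in systems with rapidly rotating phase, J. Appl. Math. Mech. 48 (1984).
\bibitem{Nir} L. Nirenberg, An abstract form of the nonlinear Cauchy--Kowalewski theorem, J. Differential Geom. 6 (1972).
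\bibitem{Ni77} T. Nishida, A note on a theorem of Nirenberg, J. Differential Geom. 12 (1977).
\bibitem{Ni78} T. Nishida, Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation, Comm. Math. Phys. 61 (1978).
\bibitem{SR} L. Saint-Raymond, Convergence of solutions to the Boltzmann equation in the incompressible Euler limit, Arch. Ration. Mech. Anal. 166 (2003).
\bibitem{SC} M. Sammartino, R. Caflisch, Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space I, II, Comm. Math. Phys. 192 (1998).
\bibitem{SSBF} C. Sulem, P.-L. Sulem, C. Bardos, U. Frisch, Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability, Comm. Math. Phys. 80 (1981).
\bibitem{UYY} S. Ukai, T. Yang, S.-H. Yu, Nonlinear boundary layers of the Boltzmann equation I. Existence, Comm. Math. Phys. 236 (2003).
\bibitem{WWZ} C. Wang, Y. Wang, Z. Zhang, Zero-viscosity limit of the compressible Navier--Stokes equations in the analytic setting, arXiv:2305.09393.
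\bibitem{Yu} S.-H. Yu, Hydrodynamic limits with shock waves of the Boltzmann equation, Comm. Pure Appl. Math. 58 (2005).
\bibitem{Zak} V. E. Zakharov, Benney equations and quasiclassical approximation in the method of the inverse problem, Funct. Anal. Appl. 14 (1980).
\end{thebibliography}

\end{document}
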